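\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorema}{Theorem}
\renewcommand{\thetheorema}{\Alph{theorema}}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\theoremstyle{definition}
\newtheorem{notation}{Notation}
\newtheorem{remark}{Remark}
\DeclareMathOperator{\Alt}{Alt}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\PSL}{PSL}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\tr}{tr}
\newcommand{\F}{\mathbb{F}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\smalltitle}[1]{\par\medskip\noindent\emph{#1}\nopagebreak\par\smallskip}

\begin{document}
\title{Connectivity of the product replacement graph of a finite group}
\author{Claude}
\date{Autonomous unpublished manuscript}
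\maketitle

\begin{abstract}
We prove that the product replacement graph on the generating $k$-tuples of a finite group $G$ is connected whenever $k>d(G)$ and $k\ge c(\log\log|G|)^3$, where $c$ is an absolute constant. For a simple group of Lie rank $r$ over any finite field, or an alternating group of degree $r$, the condition $k\ge c(\log 2r)^3$ suffices. The main step does not use the classification of simple groups: every generating tuple of an irreducible linear group of degree $n$ is Nielsen equivalent to one in which $O(\log^3n)$ entries already generate an irreducible group.
\end{abstract}

\section{Introduction}

Apart from free groups and algebraic groups, the groups in this paper are finite. Logarithms are to the base~$2$, and $d(G)$ is the least number of generators of~$G$.

Bounds for the number of maximal subgroups of a given index tell us how many random elements generate a group. Lubotzky \cite{Lub02} used them to show that $d(G)+2\log\log|G|+4.02$ elements suffice with probability at least $1/\mathrm e$. The theory was developed further by Jaikin-Zapirain and Pyber \cite{JP}; see \cite{HQ} for recent work. The results of Ballester-Bolinches, Esteban-Romero and Jim\'enez-Seral \cite{BEJ} on almost simple groups were obtained in order to sharpen estimates of this kind.

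All these estimates take a supply of random elements for granted. In practice the elements come from the product replacement algorithm \cite{CLMNO}, which is a random walk on the following graph.

\begin{notation}
The vertices of $\Gamma_k(G)$ are the $k$-tuples $(x_1,\dots,x_k)$ that generate $G$. Two of them are adjacent if one arises from the other on replacing an entry $x_i$ by $x_ix_j^{\pm1}$ or $x_j^{\pm1}x_i$, with $j\ne i$.
\end{notation}

The walk only visits the component in which it starts, so one wants to know when $\Gamma_k(G)$ is connected. Wiegold conjectured that this holds for every non-abelian simple group and every $k\ge3$. Pak asked whether it holds for every group as soon as $k>d(G)$. Both problems are surveyed in \cite{Pak,Lub11}.

Dunwoody \cite{Dun} answered Pak's question for soluble groups. Wiegold's conjecture was proved by Gilman \cite{Gil} for $\PSL_2(p)$, by Evans \cite{Eva} for $\PSL_2(2^f)$ and the Suzuki groups, and by Garion \cite{Gar} for $\PSL_2(q)$ when $k\ge4$. Avni and Garion \cite{AG} proved connectivity for groups of Lie type when $k$ exceeds a function of the rank. For arbitrary groups, the best condition known to us is $k\ge d(G)+\mu(G)$, where $\mu(G)\le\log|G|$ is the largest size of an irredundant generating set (see \cite{DS,Pak}). The number $\mu(G)$ can be of the order of $\log|G|$, and for simple groups it grows at least linearly with the rank. There is therefore an exponential gap between this condition and Lubotzky's theorem. Our first result reduces it to a polynomial one.

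\begin{theorema}\label{thA}
There is an absolute constant $c$ such that $\Gamma_k(G)$ is connected whenever $|G|\ge4$,
\[
k>d(G)\qquad\text{and}\qquad k\ge c(\log\log|G|)^3 .
\]
\end{theorema}

In particular, Pak's question has a positive answer for every group with $d(G)\ge c(\log\log|G|)^3$. For simple groups, the bound does not involve the field.

\begin{notation}
For a non-abelian simple group $S$, let $r(S)$ be the degree if $S$ is alternating, the rank of the ambient algebraic group if $S$ is of Lie type, and $1$ otherwise. When $S$ has several descriptions, we fix one.
\end{notation}

\begin{theorema}\label{thB}
There is an absolute constant $c$ such that $\Gamma_k(S)$ is connected for every non-abelian simple group $S$ and every $k\ge c(\log 2r(S))^3$.
\end{theorema}

Both theorems rest on a statement about linear groups, for which we need a relative form of Nielsen equivalence.

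\begin{notation}
Let $R\le G$. An \emph{$R$-move} on a tuple of elements of $G$ permutes the entries, inverts an entry, or multiplies an entry on either side by an element of the subgroup generated by $R$ and the other entries. Tuples joined by a sequence of $R$-moves are \emph{$R$-equivalent}. When $R=1$ we just say \emph{equivalent}.

Let $V$ be a $G$-module over an algebraically closed field, and let $H\le K\le G$. We say that $H$ is \emph{dense in $K$} (on $V$) if the $K$-composition factors of $V$ are irreducible for $H$, and non-isomorphic ones remain non-isomorphic for~$H$.
\end{notation}

\begin{theorema}\label{thC}
Let $G=\langle R,x_1,\dots,x_k\rangle$, and let $V$ be a $G$-module of dimension at most $2^\ell$ over an algebraically closed field, where $\ell$ is a positive integer. If $k\ge100\ell^3$, then $(x_1,\dots,x_k)$ is $R$-equivalent to a tuple $(y_1,\dots,y_k)$ such that $\langle R,y_1,\dots,y_{10\ell}\rangle$ is dense in~$G$.
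\end{theorema}

\begin{remark}
We do not settle Wiegold's conjecture or Pak's question in full: the values of $k$ below our thresholds remain untreated. Theorem~\ref{thC} cannot hold with a bounded number of generators, because no proper subgroup of $C_2^\ell$ is dense on the regular module over $\mathbb C$. We do not know whether $\ell^3$ can be replaced by~$\ell$.
\end{remark}

Theorem~\ref{thC} is independent of the classification of finite simple groups, but Theorems~\ref{thA} and~\ref{thB} use it. Several ideas in the proofs come from earlier work. Multiplying a generator by a random element in order to leave many subgroups at once is a form of the random subproduct method of \cite{BCFLS}. Lemma~\ref{lem-average} is the usual submodularity argument behind Harder--Narasimhan filtrations. Lemma~\ref{lem-products} is in the spirit of the hitting sets of Forbes and Shpilka \cite{FS}. The treatment of abelian chief factors is Dunwoody's, and Avni and Garion already used the work of Larsen and Pink \cite{LP} in bounded rank. Our notation for simple groups follows \cite{KL}.

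\section{Proofs}

We shall often use the following observation. If $R'$ is generated by $R$ and some entries of a tuple, then an $R'$-move on the other entries is an $R$-move on the whole tuple.

\smalltitle{Linear groups}

Until the end of the proof of Theorem~\ref{thC}, the field $\F$ is algebraically closed, $V$ is an $\F G$-module of dimension $n\le2^\ell$, and
\[
t=10\ell,\qquad b=\ell(2\ell^2+1).
\]
For $H\le G$, let $\cA(H)$ be the subalgebra of $\End(V)$ spanned by the image of $H$, and let $J(H)$ be its radical. Put $a(H)=\dim\cA(H)/J(H)$, and let $\lambda(H)\ge0$ be the largest integer with $J(H)^{\lambda(H)}\ne0$, where $J(H)^0=\cA(H)$.

Suppose that $H\le K$. A Wedderburn complement of $J(H)$ embeds in $\cA(K)/J(K)$. Hence $a(H)\le a(K)$, with equality exactly when $H$ is dense in $K$. In that case
\begin{equation}\label{eq-dense}
\cA(K)=\cA(H)+J(K),\qquad J(H)=\cA(H)\cap J(K).
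\end{equation}
The symbol $\mathbb E_u$ denotes the average over the elements $u$ of a group.

\begin{lemma}\label{lem-average}
Let $M$ be a finite-dimensional $K$-module, $U$ a subspace of $M$, and $\theta$ a real number. If the inequality
\[
\mathbb E_{u\in K}\dim\bigl((uU+X)/X\bigr)\ge\theta\dim(M/X)
\]
holds for all submodules $X$ of $M$, then it holds for all subspaces~$X$.
\end{lemma}

\begin{proof}
Let $g(X)$ be the left side minus the right side. Then $g$ is $K$-invariant and $g(X+X')+g(X\cap X')\le g(X)+g(X')$. So the subspaces at which $g$ is least are closed under sums. The largest of them is a submodule, and $g$ is non-negative there.
\end{proof}

\begin{lemma}\label{lem-compress}
Let $H$ be dense in $K$, and let $z_1,\dots,z_t\in K$. There are $u_1,\dots,u_t\in H$ such that $\langle z_1u_1,\dots,z_tu_t\rangle$ is dense in~$K$.
\end{lemma}

\begin{proof}
Let $W$ run over the isomorphism classes of $K$-composition factors of $V$. We construct subspaces $E_W\le\End(W)$, starting with the scalars. At each step we take two new elements $y=z_iu$ and $y'=z_{i+1}u'$, with $u,u'\in H$, and replace every $E_W$ by $E_W+yE_Wy'$.

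Let $x$ and $x'$ be the values of $\dim E_W/\dim\End(W)$ before and after a step. The increase in dimension is the dimension of the image of $u(E_Wz_{i+1})u'$ in $\End(W)/z_i^{-1}E_W$. Since $H\times H$ is irreducible on $\End(W)$, Lemma~\ref{lem-average} gives $\mathbb E(x'-x)\ge x(1-x)$. As $x\le x'\le2x$, we obtain
\[
\mathbb E\Bigl(\frac1{x'}-1\Bigr)\le\frac1x-1-\frac{\mathbb E(x'-x)}{2x^2}\le\frac12\Bigl(\frac1x-1\Bigr).
\]
So some choice of $u,u'$ at least halves the sum of the numbers $1/x-1$ over all $W$. This sum is initially less than $4^\ell$, and each non-zero term exceeds $4^{-\ell}$. It is therefore zero after $4\ell$ steps, and the first $8\ell$ elements generate a group that is irreducible on every~$W$.

Suppose that two distinct classes $W,W'$ are isomorphic for the group generated so far. The isomorphism is unique up to a scalar. The elements of $K$ commuting with it form a subgroup that does not contain $H$, and $z_iu$ lies in this subgroup for at most half of the $u\in H$. So each further element can be chosen to separate at least half of the remaining pairs. There are fewer than $4^\ell$ pairs, so $2\ell$ further elements suffice.
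\end{proof}

It follows that, if $R$ and some entries of a tuple generate a dense subgroup and $t$ other entries are available, then after $R$-moves those $t$ entries generate a dense subgroup. We refer to this as \emph{compression}.

Call a composition factor of $V$ \emph{large} if its dimension exceeds $3n/4$. Let $\delta(H)$ be the dimension of the large $H$-composition factor, or $0$ if there is none. The function $\delta$ is increasing. If $H\le K$ and $\delta(H)=\delta(K)>0$, then $H$ is irreducible on the large factor of~$K$.

\begin{lemma}\label{lem-large}
Let $H\le K\le G$ with $\delta(H)>0$, and let $z\in G$. There is $u\in K$ such that $\delta(\langle H,zu\rangle)\ge\frac12\bigl(\delta(H)+\delta(K)\bigr)$.
\end{lemma}

\begin{proof}
In a Wedderburn complement of $J(H)$, let $M$ be the simple component belonging to the large factor, and let $e$ be the identity of $M$. Then $e$ has rank $\delta(H)$, and $eV$ is a simple $M$-module. Regard $V^*$ as a right module. For $B\ge H$, put
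\[
V_B=\cA(B)eV,\qquad V_B^*=V^*e\,\cA(B).
\]
A proper $B$-submodule of $V_B$ meets $eV$ trivially, and so is annihilated by $e$. This has two consequences. First, $eV$ embeds in every non-zero quotient module of $V_B$; the corresponding statement holds for $V_B^*$. Second, the subspace of $V_B$ orthogonal to $V_B^*$, which is the largest submodule annihilated by $e$, is the unique maximal submodule. The quotient has dimension at least $\delta(H)$, so it is the large factor. Thus the natural pairing on $V_B^*\times V_B$ has rank $\delta(B)$.

Let $y=zu$, $B=\langle H,y\rangle$ and $f=z^{-1}ez$. Restricting the pairing to $(V^*e+V^*ey^{-1})\times(eV+yeV)$, we find
\begin{equation}\label{eq-rank}
\delta(B)\ge\rk\begin{pmatrix}e&eye\\ ey^{-1}e&e\end{pmatrix}
=\delta(H)+\rk\bigl(eu^{-1}(1-f)ue\bigr).
\end{equation}
The bilinear form $(\varphi,v)\mapsto\varphi((1-f)v)$ on $V_K^*\times V_K$ has rank $\rho\ge\delta(K)-\delta(H)$. Let $Q^*$ and $Q$ be the quotients of $V_K^*$ and $V_K$ by its two radicals; both have dimension $\rho$. By the first consequence above, Lemma~\ref{lem-average} applies with $\theta=3/4$. The images of $V^*eu^{-1}$ in $Q^*$ and of $ueV$ in $Q$ therefore each have average dimension at least $3\rho/4$. The last rank in \eqref{eq-rank} is at least the sum of these two dimensions minus $\rho$, so its average is at least~$\rho/2$.
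\end{proof}

The next two lemmas deal with the radical.

\begin{lemma}\label{lem-products}
Let $E$ be a finite-dimensional space and let $M_1,\dots,M_m\colon E\to\End(V)$ be linear maps, where $m\le2^j$. Every product $M_1(v_1)\cdots M_m(v_m)$ is a linear combination of products of this form with $\dim\langle v_1,\dots,v_m\rangle\le1+2\ell j$.
\end{lemma}

\begin{proof}
We use induction on $j$, the case $m=1$ being clear. Split the product into two parts of length at most $2^{j-1}$, and put $\sigma=1+2\ell(j-1)$. Let $\varphi$ be a linear form on $\End(V)$ that vanishes on the products with $\dim\langle v_1,\dots,v_m\rangle\le\sigma+2\ell$. By induction, it is enough to show that
\[
f(U,U')=\varphi\bigl(\alpha(U)\beta(U')\bigr)
\]
vanishes on $E^\sigma\times E^\sigma$. Here $\alpha(U)$ is the first part evaluated at fixed linear combinations of the entries of $U=(u_1,\dots,u_\sigma)$, and $\beta(U')$ is defined in the same way for the second part.

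Suppose that $f\ne0$. Choose a minimal set $I\subseteq\{1,\dots,\sigma\}$ such that $f$ is not identically zero on the subspace defined by $u_i=u_i'$ for $i\notin I$. Then $|I|>2\ell$, by the choice of $\varphi$. We work on this subspace. For $T\subseteq I$, let $U_T$ be the tuple with entry $u_i'$ for $i\in T$ and entry $u_i$ otherwise.

If $T\ne T'$, then $U_T$ and $U_{I\setminus T'}$ agree at some position of $I$, so $f(U_T,U_{I\setminus T'})=0$ by minimality. On the other hand, each $f(U_T,U_{I\setminus T})$ is a non-zero polynomial, since it is obtained from $f(U,U')$ by interchanging variables. At a point where none of these polynomials vanishes, the $2^{|I|}$ matrices $\alpha(U_T)$ are linearly independent. This contradicts $\dim\End(V)\le4^\ell$.
\end{proof}

\begin{lemma}\label{lem-radical}
Suppose that $R$ is dense in $K=\langle R,x_1,\dots,x_k\rangle$ and that $k\ge b$. There is an $R$-equivalent tuple $(y_1,\dots,y_k)$ with $\lambda(\langle R,y_1,\dots,y_b\rangle)=\lambda(K)$.
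\end{lemma}

\begin{proof}
Put $J=J(K)$ and $\lambda=\lambda(K)$. By \eqref{eq-dense}, we may assume that $\lambda\ge1$. It suffices to show that, if $k>b$, then there is $\varepsilon\in\{0,1\}^{k-1}$ such that
\[
K_\varepsilon=\langle R,\ x_1x_k^{\varepsilon_1},\dots,x_{k-1}x_k^{\varepsilon_{k-1}}\rangle
\]
has $\lambda(K_\varepsilon)=\lambda$, since this step can be repeated.

Let $\Sigma$ be a Wedderburn complement of $J(R)$ in $\cA(R)$, so that $\cA(K)=\Sigma\oplus J$. In $\cA(K)$, write
\[
x_i=s_i(1+n_i)\quad(i<k),\qquad x_k=(1+n_k)s_k,
\]
with $s_i\in\Sigma$ and $n_i\in J$. Then $\cA(K_\varepsilon)$ contains $(1+n_i)(1+n_k)^{\varepsilon_i}-1$, which is congruent to $n_i+\varepsilon_in_k$ modulo $J^2$.

The algebra $\cA(K)$ is generated by $\Sigma$, $J(R)$ and the $n_i$. Hence there is a non-zero product of $\lambda$ elements of $J(R)\cup\{n_1,\dots,n_k\}$, interleaved with elements of $\Sigma$. In this product, replace each factor $n_i$ by a separate variable $v\in\F^k$, evaluated as $\sum_i v^{(i)}n_i$. If there is no such factor, any $\varepsilon$ will do. Otherwise we obtain a non-zero multilinear map
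\[
\tau(v_1,\dots,v_m)=M_1(v_1)\cdots M_m(v_m),\qquad m\le\lambda<2^\ell .
\]
Since $J^{\lambda+1}=0$, changing a factor by an element of $J^2$ does not change the product. So it is enough to find $\varepsilon$ such that $\tau$ is non-zero at some $v_1,\dots,v_m$ in the hyperplane
\[
E_\varepsilon=\{(\nu,\ \nu\cdot\varepsilon):\nu\in\F^{k-1}\}.
\]

Put $\sigma=1+2\ell^2$. By Lemma~\ref{lem-products}, we can substitute for the $v_i$ fixed linear combinations of $\sigma$ vectors $(\nu_j,\mu_j)\in\F^{k-1}\times\F$, so that some matrix entry of $\tau$ becomes a non-zero polynomial $P(\nu,\mu)$. Its degree is less than $2^\ell$. Consider two conditions on $\nu=(\nu_1,\dots,\nu_\sigma)$:
\begin{enumerate}
\item $P(\nu,\cdot)$ is not the zero polynomial;
\item no non-zero polynomial of degree less than $2^\ell$ vanishes at all the points $(\nu_1\cdot\varepsilon,\dots,\nu_\sigma\cdot\varepsilon)$ with $\varepsilon\in\{0,1\}^{k-1}$.
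\end{enumerate}
Both conditions are Zariski open, and the first can be satisfied. So can the second. Indeed, since $k-1\ge\sigma\ell$, we can support the $\nu_j$ on disjoint sets of $\ell$ coordinates, with entries whose subset sums are distinct. The points in~2 then form a grid with sides of size $2^\ell$. Hence some $\nu$ satisfies both conditions, and this gives the required~$\varepsilon$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thC}]
Put $k_h=b+2t+1+22\ell h$. We show by induction on $h\ge0$ that the conclusion holds, for all $G$, $R$ and $V$ with $\dim V\le2^\ell$, in each of the following situations.
\begin{itemize}
\item[$(\mathrm I_h)$] $V$ is irreducible, $\dim V\le(4/3)^h$, and $k\ge k_h$.
\item[$(\mathrm{II}_h)$] Every composition factor of $V$ has dimension at most $(4/3)^h$ or is irreducible for $R$, and $k\ge k_h+t$.
\end{itemize}
Since $(4/3)^3>2$ and $k_{3\ell}+t\le100\ell^3$, the theorem follows from $(\mathrm{II}_{3\ell})$. The case $(\mathrm I_0)$ is trivial.

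\emph{$(\mathrm I_h)$ implies $(\mathrm{II}_h)$.} We treat the isomorphism classes of composition factors one at a time. Suppose that $R$ and $t$ entries generate a subgroup $R'$ that is dense on the sum of those already treated, and let $W$ be the next one. By $(\mathrm I_h)$, applied with $R'$ in place of $R$ if necessary, we can add $t$ entries and obtain a group irreducible on $W$. For this group, $W$ is isomorphic to at most one of the earlier factors. Some entry fails to commute with such an isomorphism, and we add it. We have used at most $2t+1$ entries, and $k\ge3t+1$, so compression brings the number back to~$t$.

\emph{$(\mathrm{II}_{h-1})$ implies $(\mathrm I_h)$.} Suppose that $A$ is generated by $R$ and some entries of the current tuple. By a \emph{$j$-extension} of $A$ we mean a subgroup generated by $A$ and $j$ entries of a tuple that is $A$-equivalent to the tuple of remaining entries. Put $j=k-2\ell-t$.

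\emph{Step 1. After $R$-moves, there is a subgroup $R'$, generated by $R$ and at most $t+\ell$ entries, such that every $j$-extension $K$ of $R'$ satisfies $\delta(K)=\delta(R')$.}

If every $j$-extension of $R$ has $\delta=0$, take $R'=R$. So assume that this is not the case. We make the following claim.
\begin{quote}
Let $A$ be generated by $R$ and $i\le j$ entries, with $\delta(A)>0$. Then $A$ has an $\ell$-extension $A'$ such that every $(k-i-2\ell)$-extension of $A'$ has the same value of $\delta$ as~$A'$.
\end{quote}
To prove it, choose a $(k-i-\ell)$-extension $K$ of $A$ with $\delta(K)$ as large as possible, and let $z_1,\dots,z_\ell$ be the entries that are left over. Put $A_0=A$. Lemma~\ref{lem-large}, applied to $A_{s-1}\le\langle K,z_1,\dots,z_{s-1}\rangle$ and $z_s$, gives $A_s=\langle A_{s-1},z_su_s\rangle$ with
\[
\delta(K)-\delta(A_s)\le\tfrac12\bigl(\delta(K)-\delta(A_{s-1})\bigr).
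\]
Replacing $z_s$ by $z_su_s$ is an $A$-move. The group $A'=A_\ell$ satisfies $\delta(A')\ge\delta(K)$, and the claim follows from the maximality of $\delta(K)$.

Apply the claim first to a $j$-extension $A$ of $R$ with $\delta(A)>0$. Then $A'$ is irreducible on the large factor $W$ of a $t$-extension of $A'$. By compression on $W$, we find a $t$-extension of $R$ that is irreducible on $W$, and so has $\delta>0$. A second application of the claim, to this group and with $i=t$, gives~$R'$.

\emph{Step 2.} Choose a $j$-extension $K$ of $R'$ for which $(a(K),\lambda(K))$ is lexicographically largest. By Step~1, every $K$-composition factor of $V$ has dimension at most $(4/3)^{h-1}$ or is irreducible for $R'$. Also $j\ge k_{h-1}+t\ge b+3t+1$. Apply $(\mathrm{II}_{h-1})$ to $K$ and its $j$ generators over $R'$, and then apply Lemma~\ref{lem-radical}. We obtain a $(t+b)$-extension $A\le K$ of $R'$ with
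\[
a(A)=a(K),\qquad\lambda(A)=\lambda(K)=:\lambda .
\]

Let $y$ be any entry of the current tuple. Since $j>t+b$, some $j$-extension $K'$ of $R'$ contains $A$ and $y$. By the choice of $K$, the group $A$ is dense in $K'$ and $\lambda(K')\le\lambda$. By \eqref{eq-dense}, the non-zero $A$-submodule $J(A)^\lambda V$ is annihilated by $J(K')$, and hence is invariant under $K'$. As $y$ is arbitrary, this submodule is $G$-invariant, so it equals $V$. Therefore $\lambda=0$.

Now \eqref{eq-dense} gives $\cA(K')=\cA(A)$ for each of these groups $K'$. So $\cA(A)=\cA(G)$, and $A$ is irreducible. It is generated by $R$ and at most $2t+\ell+b\le k-t$ entries. A final compression proves $(\mathrm I_h)$.
\end{proof}

\smalltitle{Non-abelian minimal normal subgroups}

We now keep track of a subgroup $A$ generated by some entries of a generating tuple of $G$. We enlarge $A$ by performing $A$-moves on the other entries and adjoining some of them. The number of entries adjoined is the \emph{cost}. If the entries run out, then $A=G$, and every property that we seek holds. From now on $c$ and $O(\cdot)$ refer to absolute constants, and \emph{bounded} means bounded by an absolute constant.

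\begin{lemma}\label{lem-tools}
Let $G_0\le G$, and let $W$ be an irreducible $G_0$-module over $\overline\F_p$.
\begin{enumerate}
\item At cost $O\bigl(\log^3(2|G:G_0|\dim W)\bigr)$, we can arrange that $G=AG_0$ and that $A\cap G_0$ is irreducible on~$W$.
\item If $G=AG_0$ and $A\cap G_0\le Y<G_0$, then at cost $1$ we can arrange that $A\cap G_0\not\le Y$.
\item If $G=AG_0$ and $A\cap G_0$ is irreducible on $W$, then at cost $2$ we can arrange that the traces of $A\cap G_0$ on $W$ generate the same field as those of~$G_0$.
\end{enumerate}
\end{lemma}

\begin{proof}
1. The induced module $V=\operatorname{Ind}_{G_0}^GW$ is a direct sum of $|G:G_0|$ blocks. Fix a non-trivial finite subgroup of $\overline\F_p^{\times}$, and let $D$ be the group of transformations that act on each block by a scalar from it. The blocks are the homogeneous components of $V$ for $D$. So, for $H\le G$, the group $D\rtimes H$ is irreducible on $V$ if and only if $G=HG_0$ and $H\cap G_0$ is irreducible on $W$. Apply Theorem~\ref{thC} to $D\rtimes G$, with $R=D\rtimes A$, and read the moves modulo~$D$.

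2. Put
\[
\widehat Y=\{g\in G: AgA\cap G_0\subseteq Y\}.
\]
Let $g,g'\in\widehat Y$ and suppose that $a_1gg'a_2\in G_0$, with $a_1,a_2\in A$. Choose $a\in A$ with $a_1ga\in G_0$. Then $a_1gg'a_2=(a_1ga)(a^{-1}g'a_2)\in Y$. So $\widehat Y$ is a subgroup containing $A$. For $H\ge A$, we have $H\le\widehat Y$ if and only if $H\cap G_0\le Y$. Hence some entry lies outside $\widehat Y$, and we adjoin it.

3. For $H\ge A$, let $\kappa(H)$ be the field generated by the traces of $H\cap G_0$, and let $\cR(H)$ be the $\F_p$-span of the image of $H\cap G_0$ in $\End(W)$. By absolute irreducibility, $\cR(H)$ is a full matrix algebra of degree $\dim W$ over $\kappa(H)$. In particular $\cR(H)=\kappa(H)\cR(A)$.

Let $z_1,z_2$ be two of the remaining entries, and let $K$ be generated by all the other entries. For a prime $\pi$ dividing $|\kappa(K):\kappa(A)|$, let $\kappa_\pi$ be the largest subfield of $\kappa(G)$ whose degree over $\F_p$ has smaller $\pi$-part than that of $\kappa(K)$. Let $Y_\pi$ consist of the elements of $G_0$ whose image lies in $\kappa_\pi\cR(A)$. The $\F_p$-span of $K\cap Y_\pi$ has dimension at most $\dim_{\F_p}\cR(K)/\pi$, so
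\[
|K:K\cap\widehat Y_\pi|\ge|K\cap G_0:K\cap Y_\pi|\ge\pi .
\]
Since $\sum_\pi\pi^{-2}<1$, there are $u_1,u_2\in K$ such that $A'=\langle A,z_1u_1,z_2u_2\rangle$ lies in no $\widehat Y_\pi$. Then $\kappa(A')$ lies in no $\kappa_\pi$, so $\kappa(A')\supseteq\kappa(K)$. Finally, let $Y$ consist of the elements of $G_0$ whose image lies in $\cR(A')$. Then $\widehat Y$ contains $\langle K,A'\rangle=G$, and $\kappa(A')=\kappa(G)$.
\end{proof}

\begin{proposition}\label{prop-cover}
Let $N\cong S^m$ be a non-abelian minimal normal subgroup of $G$, where $S$ is one of its simple factors. Let $G_0$ consist of the elements that normalise $S$ and, if $S$ is of Lie type, induce inner-diagonal automorphisms on it. Put $w=2|G:G_0|\,r(S)$. Every generating tuple of $G$ with an entry in $N\setminus\{1\}$ is equivalent to one in which $O(\log^3w)$ entries generate a subgroup containing~$N$.
\end{proposition}

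\begin{proof}
We begin with $A$ generated by the given entry, so that $A\cap N\ne1$. By Lemma~\ref{lem-tools}(1) for the trivial module, we may assume that $G=AG_0$. For $H\ge A$, let $X(H)$ be the image of $H\cap G_0$ in $\Aut(S)$. The main task is to arrange that $X(A)\ge S$ at cost $O(\log^3w)$.

If $X(A)\ne X(G)$, then Lemma~\ref{lem-tools}(2) enlarges $X(A)$ at cost $1$. This settles the case in which $|S|$ is bounded. So we assume that $|S|$ is large.

\smalltitle{Alternating groups}
Let $S=\Alt(r)$. Apply Lemma~\ref{lem-tools}(1) to the trivial module for the stabiliser in $G_0$ of six of the $r$ points. This subgroup has index at most $|G:G_0|r^6$ in $G$. Afterwards $X(A)$ is $6$-transitive, and so contains~$S$.

\smalltitle{Groups of Lie type: enlarging $A$}
Let $p$ be the characteristic of $S$, and fix a large absolute constant $n_0>248$. If $S$ is classical of dimension at least $n_0$, let $V$ be its natural module over $\overline\F_p$. Here odd-dimensional orthogonal groups in characteristic $2$ are regarded as symplectic. Otherwise, let $V$ be a non-trivial irreducible projective module of least dimension over $\overline\F_p$; this dimension is less than $n_0$. Put $n=\dim V$. In both cases $X(G)\le\PGL(V)$, and $X(G)$ acts linearly on $\End(V)$.

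We claim that, at cost $O(\log^3w)$, we can make the following statements true for $X=X(H)$ and every $H\ge A$.
\begin{itemize}
\item[(a)] $X$ is irreducible on each $X(G)$-composition factor of $\End(V)$. Its traces on these factors generate a field $\kappa$ that does not depend on~$H$.
\item[(b)] Every non-trivial normal subgroup of $X$ is irreducible on~$V$.
\item[(c)] If $n\ge n_0$, every $X$-invariant subspace of $\End(V)$ that contains a non-scalar has dimension greater than $n^2/3$.
\end{itemize}

\emph{Suppose that $n<n_0$.} Using Lemma~\ref{lem-tools}(2) at most $n^4$ times, we arrange that $X(A)$ and $X(G)$ span the same algebra of operators on $\End(V)$. Lemma~\ref{lem-tools}(3) then gives~(a).

A non-trivial normal subgroup of $X$ spans a non-scalar subalgebra $B$ of $\End(V)$. This is invariant under $X$, and hence under $S$. The radical of $B$ is zero because $S$ is irreducible on $V$. Since $|S|>n!$, the group $S$ fixes the primitive central idempotents of $B$, so $B$ is simple. If $B\ne\End(V)$, then $V$ is a tensor product of two smaller projective $S$-modules, contrary to the choice of $V$. This proves~(b).

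\emph{Suppose that $n\ge n_0$.} We recall the composition factors of $\End(V)$ for $S$ (see \cite[\S5.4]{KL}). One or two of them have dimension at least $n(n-1)/2-2$; we call these \emph{big}. At most four are trivial. If $p=2$ and $S$ is symplectic or orthogonal, there is one further factor, a Frobenius twist of $V$. Parts 1 and~3 of Lemma~\ref{lem-tools} give~(a).

Let $U$ be the largest $X(A)$-submodule of $\End(V)$ with no big composition factor. It has length at most $5$. If it is not $X(G)$-invariant, we apply Lemma~\ref{lem-tools}(2) to its stabiliser, and $U$ becomes smaller. So we may assume that $U$ is $S$-invariant. We show that it consists of scalars, which gives~(c).

This is clear if all its composition factors are trivial, since $S$ is perfect. Otherwise $S$ is symplectic or orthogonal. Let $v$ be a non-zero singular vector defined over the field of $S$; in the symplectic case all vectors count as singular. Choose a long root element $g=1+\nu$ with $v=\nu v'$ for some $v'$. Then $\nu$ has rank at most $2$, so $g-1$ has rank at most $2+4$ on $U$. Thus the space of commutators $\nu\varphi-\varphi\nu$, for $\varphi\in U$, has dimension at most $6$. Since
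\[
\varphi v=\nu\varphi v'-(\nu\varphi-\varphi\nu)v',
\]
we have $\dim Uv\le8$. The space $Uv$ is invariant under the stabiliser of $v$. This stabiliser is irreducible on $v^\perp/\langle v\rangle$, and its unipotent radical moves every vector outside $v^\perp$ by vectors that span $v^\perp/\langle v\rangle$. Hence $Uv\le\langle v\rangle$. So all these singular vectors are eigenvectors of each $\varphi\in U$, and perpendicular ones have the same eigenvalue. They span $V$ and their perpendicularity graph is connected, so $\varphi$ is scalar.

To deduce (b), define $B$ as before. If its radical were non-zero, the last non-zero power of the radical would have square zero, and so dimension at most $n^2/4$. This contradicts (c). The centre of $B$ then has dimension at most $n$, so it is scalar. Thus $B$ is a matrix algebra of degree dividing $n$ and of dimension greater than $n^2/3$, that is, $B=\End(V)$.

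\smalltitle{Groups of Lie type: the possible orders of $X$}
We claim that, as $H$ varies, $\log|X|$ stays in a union of boundedly many intervals, each of length $O(\log^2n)$. A strictly increasing chain of groups $X(H)$ then has length $O(\log^2n)$. So Lemma~\ref{lem-tools}(2) gives $X(A)=X(G)\ge S$ at cost $O(\log^2n)$.

We use three standard facts about irreducible subgroups of $\PGL(V)$. An abelian one has order $n^2$ and is self-centralising, so its normaliser has order $n^{O(\log n)}$. A perfect one has trivial centraliser. Finally, suppose that the linear lift of a perfect one is realised over a finite field $E$. Then its normaliser preserves the $E$-span of this lift, and so lies in $\PGL_n(E)$ by the Skolem--Noether theorem.

\emph{Suppose that $n<n_0$.} By (b), we have $O_p(X)=1$. By \cite[Theorem~0.2]{LP}, applied to the action on $\End(V)$, there are normal subgroups $X_2\le X_1$ of $X$ such that $|X:X_1|$ is bounded, $X_2$ is abelian, and $X_1/X_2$ is a direct product of simple groups of Lie type in characteristic $p$. We may discard the groups $X$ of bounded order. Then (b) and the facts above show that $X_2=1$ and that $X_1\cong T^s$ is a minimal normal subgroup. Both $s$ and the rank of $T$ are bounded.

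Let $T$ be defined over $\F_q$. The irreducible modules in characteristic $p$ of its covering group are realised over $\F_{q^6}$. So $X\le\PGL_n(\F_{q^6})$, and $\kappa$ lies in an extension of $\F_q$ of bounded degree. On the other hand, $X$ acts faithfully on the sum of the composition factors of $\End(V)$, which are realised over $\kappa$. Hence $q\le|X|\le|\kappa|^{n^4}$. For a given $\kappa$, this leaves boundedly many possibilities for $q$, and therefore for~$|X|$.

\emph{Suppose that $n\ge n_0$.} We may discard the groups of order $n^{O(\log n)}$. So a minimal normal subgroup of $X$ is of the form $T^s$, with $T$ non-abelian and simple, and $V=V_1\otimes\dots\otimes V_s$ accordingly. The sum of the algebras $\End(V_i)$ is $X$-invariant, and has dimension at most $n\log n$ if $s\ge2$. By (c), we have $s=1$, and $T\le X\le\Aut(T)$. If $T$ is sporadic, or of Lie type in a characteristic other than $p$, then $|X|\le n^{O(\log n)}$ by the lower bounds for degrees in \cite{LS}.

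Let $T=\Alt(u)$. The lifts of the $3$-cycles span an invariant subspace of dimension at most $u^3/3$, so (c) gives $n<u^{3/2}$. For large $u$, the only non-trivial irreducible projective module of $\Alt(u)$ of dimension less than $u^{3/2}$ is the fully deleted permutation module \cite{Jam,Wag}. Thus $u\in\{n+1,n+2\}$, and $|X|$ has at most four values.

There remains the case in which $T$ is of Lie type over $\F_q$, with $q=p^f$. Let $\mathbf T$ be the corresponding simply connected algebraic group. By Steinberg's theorem, $V$ is a tensor product of Frobenius twists of restricted $\mathbf T$-modules, indexed by $\mathbb Z/f\mathbb Z$. At most $\log n$ of them are non-trivial. Field automorphisms translate the indices, and those occurring in $X$ preserve the set of indices of the non-trivial factors. So the subgroup $X_0$ of inner-diagonal automorphisms in $X$ has index $O(\log n)$.

By Schur's lemma, the elements of $X_0$ act on $\End(V)$ as elements of $\mathbf T$ do. The Lie algebra of $\mathbf T$ acts irreducibly on a non-trivial restricted factor. Its image therefore gives an $X_0$-invariant subspace of $\End(V)$ that contains non-scalars and has dimension at most $\dim\mathbf T$. By (c),
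\[
n^2=O(\log n\cdot\dim\mathbf T).
\]
For large $n_0$, it follows that $T$ is classical, of some dimension $d$ with $n<d^2/3$. For large $d$, a non-trivial irreducible module of dimension less than $d^2/3$ is a twist of the natural module or of its dual \cite[Proposition~5.4.11]{KL}. So $d=n$.

Now $X\le\PGL_n(\F_{q^2})$, and $\End(V)$ has at most seven composition factors. So $\kappa$ lies in an extension of $\F_q$ of bounded degree. Conversely, the classical group contains a subgroup $\SL_3(q)$ that acts as the sum of a natural module, its dual and a trivial module. For $g$ in this subgroup, $\tr g=\tr g^{-1}$ takes every value in $\F_q$, and the trace of $g$ on $\End(V)$ is $(\tr g)^2$. Hence $\F_q\subseteq\kappa$. This leaves boundedly many possibilities for $q$, and so for $T$. Since $|X:T|=O(n\log n)$, the claim follows.

\smalltitle{Conclusion}
We now have $X(A)\ge S$, and $A$ is transitive on the simple factors of $N$. The projection of $A\cap N$ to $S$ is non-trivial and is normalised by $X(A)$, so it equals $S$. Hence $A\cap N$ is a product of full diagonal subgroups, indexed by an $A$-invariant partition of the set of factors. The parts have equal size.

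If $A\cap N\ne N$, then $A\cap N$ is not normal in $G$, and some entry fails to normalise it. Adjoining this entry enlarges $A\cap N$. It therefore refines the partition properly, and at least halves the size of the parts. After at most $\log m\le\log w$ steps we have $A\ge N$.
\end{proof}

\smalltitle{Connectivity}

The next lemma is the counting argument of \cite{Lub02}, applied to cosets. It uses Pyber's theorem that there is an absolute constant $\beta$ such that every finite group has at most $i^\beta$ core-free maximal subgroups of index $i$ (see \cite{Lub02,LPS}).

\begin{lemma}\label{lem-coset}
Let $N$ be a non-abelian minimal normal subgroup of $G$, and let $z_1,\dots,z_s\in G$, where $s\ge\beta+2+2\log\log|G|$. There are $u_1,\dots,u_s\in N$ such that $\langle z_1u_1,\dots,z_su_s\rangle\ge N$.
\end{lemma}

\begin{proof}
Put $K=\langle z_1,\dots,z_s\rangle N$, and choose the $u_j\in N$ uniformly and independently. If the $z_ju_j$ do not generate $K$, they lie in a maximal subgroup $M$ with $MN=K$. For a given $M$, this has probability $|K:M|^{-s}$.

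The quotient of $K$ by the core of $M$ is primitive with a non-abelian socle. So this core is the intersection of the centralisers of at most two chief factors of $K$, and there are at most $\log^2|G|$ possibilities for it. The probability of failure is thus at most
\[
\log^2|G|\sum_{i\ge2}i^{\beta-s}<2^{2+\beta-s}\log^2|G|\le1.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorems~\ref{thA} and~\ref{thB}]
The equivalence classes of generating $k$-tuples are the orbits of $\Aut(F_k)$, where $F_k$ is free of rank $k$. The components of $\Gamma_k(G)$ are the orbits of the subgroup of index $2$ generated by the multiplications. Since $k>d(G)$, some generating tuple has a trivial entry, and it is fixed by the inversion of that entry. So it is enough to prove that all generating $k$-tuples are equivalent.

For Theorem~\ref{thA}, we keep $k$ fixed and argue by induction along a chief series of $G$. The conditions on $k$ that we use pass to quotients. So let $N$ be a minimal normal subgroup, and assume that all generating $k$-tuples of $G/N$ are equivalent. Fix generators $g_1,\dots,g_{k-1}$ of $G$. Every generating $k$-tuple of $G$ is then equivalent to one of the form
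\begin{equation}\label{eq-tuple}
(g_1u_1,\dots,g_{k-1}u_{k-1},u),\qquad u,u_1,\dots,u_{k-1}\in N.
\end{equation}
If $u=1$, the other entries generate $G$, and $u$ can be replaced by any element. So we may assume that $u\ne1$.

Suppose that $N$ is abelian. The first $k-1$ entries of \eqref{eq-tuple} generate $G$ modulo $N$, so we can replace $u$ by any of its $G$-conjugates. These conjugates generate $N$. Multiplying the other entries by them, we reach a tuple $(g_1,\dots,g_{k-1},u')$, which is equivalent to $(g_1,\dots,g_{k-1},1)$.

Suppose that $N\cong S^m$ is non-abelian. By \cite[Theorem~A]{BEJ}, we have $|\Out S|\le3\log|S|$. So the parameter of Proposition~\ref{prop-cover} satisfies $w=O(\log^2|G|)$. Choose $s=O((\log\log|G|)^3)$ large enough for both that proposition and Lemma~\ref{lem-coset}, and choose $c$ so that $k\ge2s$. Call $\{1,\dots,s\}$ and $\{s+1,\dots,2s\}$ the two \emph{blocks}. A block is \emph{full} for a tuple if the entries in it generate a subgroup containing $N$, and a tuple is \emph{good} if it has a full block. By Proposition~\ref{prop-cover} and \eqref{eq-tuple}, every generating tuple is equivalent to a good one.

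Let $\bar x$ be a generating $k$-tuple of $G/N$. By Lemma~\ref{lem-coset}, it has a lift $x^*$ for which both blocks are full. Every good lift of $\bar x$ is equivalent to $x^*$. Indeed, we can use its full block to make all the entries outside that block agree with $x^*$. The other block is then full, and we use it to correct the remaining entries.

Now let $\bar y$ be obtained from $\bar x$ by inverting one entry or by multiplying one entry by another. The same move takes $x^*$ to a lift of $\bar y$. This lift is good, because one of the blocks is untouched. Hence the good lifts of $\bar x$ and of $\bar y$ are all equivalent. These moves connect all the generating $k$-tuples of $G/N$, so all good generating tuples of $G$ are equivalent. This proves Theorem~\ref{thA}.

For Theorem~\ref{thB}, take $G=N=S$. Then $G_0=G$ and $w=2r(S)$, so Proposition~\ref{prop-cover} applies with $s=O\bigl((\log2r(S))^3\bigr)$. We may assume that $s\ge2$. Since $S$ is $2$-generated, there is a tuple $x^*$ for which both blocks are full, and Lemma~\ref{lem-coset} is not needed. As above, every generating tuple is equivalent to a good one, and hence to~$x^*$.
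\end{proof}

\begin{remark}
Theorem~\ref{thC} also applies to infinite linear groups. Let $\rho\colon F_k\to\GL_n(K)$ be absolutely irreducible, where $K$ is any field, $n\le2^\ell$ and $k\ge100\ell^3$. Then some free factor of rank $10\ell$ is absolutely irreducible. To see this, choose $n^2$ elements of $\rho(F_k)$ that form a basis of the matrix algebra. Take a finitely generated subring of $K$ over which $\rho$ is defined and in which the determinant of this basis is a unit. Reduction modulo a maximal ideal gives an absolutely irreducible representation over a finite field, to which Theorem~\ref{thC} applies. A free factor that is absolutely irreducible after reduction is absolutely irreducible over~$K$.

Applying this to composition factors, we see that any representation of $F_k$ of degree at most $2^\ell$ has unipotent image, provided that $k\ge100\ell^3$ and all free factors of rank $10\ell$ have unipotent image. Platonov and Potapchik \cite{PP} raised the corresponding question with a hypothesis on primitive elements only.
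\end{remark}

\end{document}
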